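# Local occupancy and the optimal approximation of independent sets in bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(d/\log^2 d)$-approximation algorithm for maximum weight independent set in graphs of maximum degree $d$. This matches the hardness results of Austrin–Khot–Safra and Bhangale–Khot up to a constant factor. The guarantee holds relative to the Lovász theta function, whose worst-case integrality gap we show to be $\Theta(d/\log^2 d)$. The proof uses a second-order version of the local occupancy method for the hard-core model.

## 1. Introduction

Graphs are finite, simple and nonempty, and logarithms are natural. For $G=(V,E)$ and $w:V\to\mathbb R_{\ge0}$, let $\alpha(G,w)$ be the maximum weight of an independent set.

The *theta body* $\mathrm{TH}(G)$ consists of all $x\in[0,1]^V$ for which there are vectors $a_0$ and $(a_u)_{u\in V}$ with
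$$\|a_0\|=1,\qquad \langle a_0,a_u\rangle=\|a_u\|^2=x_u\quad(u\in V),\qquad \langle a_u,a_v\rangle=0\quad(uv\in E).\tag{1}$$
The Lovász theta function is
$$\vartheta(G,w)=\max_{x\in \mathrm{TH}(G)}\sum_u w_ux_u\ \ge\ \alpha(G,w).$$
We omit $w$ when $w\equiv1$.

How well can $\alpha$ be approximated in graphs of maximum degree $d$, and how large can $\vartheta/\alpha$ be?

### Previous results

**Hardness.** Austrin, Khot and Safra [2] proved that approximation within a factor $cd/\log^2d$ is Unique-Games-hard, for some absolute $c>0$. Bhangale and Khot [5] proved NP-hardness, under randomized reductions, for a factor of the same order and every sufficiently large constant $d$.

**Algorithms.** Rounding the theta function gives ratio $O(d\log\log d/\log d)$ in polynomial time (Alon–Kahale [1], Halldórsson [12], Halperin [14]). Bansal [3] obtained $O(d/\log d)$ using $\operatorname{polylog} d$ levels of a semidefinite hierarchy. Bansal, Gupta and Guruganesh [4] obtained $d(\log\log d)^{O(1)}/\log^2d$ in time $\operatorname{poly}(n)\,2^{O(d)}$.

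**Integrality gap.** The best previous bound, also from [4], is
$$\vartheta(G)/\alpha(G)=O\big(d(\log\log d/\log d)^{3/2}\big).$$
Its proof is nonconstructive, and finding a corresponding algorithm was left open.

It is observed in [4] that a gap of $d(\log\log d)^{O(1)}/\log^2 d$ would follow from the conjectural bound $\alpha=\Omega(n\log d/(d\log r))$ for $K_r$-free graphs. OpenAI's recent proof of the Ajtai–Erdős–Komlós–Szemerédi conjecture, as refined by Kang, gives $\alpha=\Omega(n\log d/(rd))$. See [7] for an account and for weighted and algorithmic versions. That bound gains nothing over Turán's when $r\ge\log d$, which is the relevant range here.

### New results

We answer both questions up to a constant factor.

**Theorem 1.** *Let $G$ be an $n$-vertex graph of maximum degree at most $d$, where $d\ge2$, and let $w\ge0$. Then*
$$\vartheta(G,w)\le 7000\,\frac{d}{\log^2d}\,\alpha(G,w).$$
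*For rational $w$, a randomized algorithm finds an independent set of weight $\Omega(\vartheta(G,w)\log^2d/d)$ with probability at least $1-e^{-n}$. Its running time is polynomial in $d$ and the input size.*

By [5], unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the optimal randomized polynomial-time approximation ratio for large constant $d$ is therefore $\Theta(d/\log^2d)$. Section 6 shows that the bound on $\vartheta/\alpha$ is also tight up to a constant.

The main step is a Shearer-type theorem for vector-colourable graphs. Following Karger, Motwani and Sudan [15], for real $k\ge1$ we call $G$ *vector $(k+1)$-colourable* if there are unit vectors $(z_u)_{u\in V}$ with $\langle z_u,z_v\rangle\le-1/k$ for every edge $uv$. Put
$$b(k,d)=-\log\big(1-d^{-1/(4k)}\big).$$
This function increases with $k$. Since $1-e^{-y}\ge y/(1+y)$, we have $b(k,d)\le\log(1+4k/\log d)$.

**Theorem 2.** *Let $k\ge1$ and $d\ge3$. If $G$ is a vector $(k+1)$-colourable graph on $n$ vertices with average degree at most $d$, then*
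$$\alpha(G)\ge\frac{n\log d}{128\,d\,b(k,d)}.$$
*An independent set of at least this expected size can be found with $\lceil k^2n^4d\rceil$ steps of simulated annealing, followed by greedy post-processing.*

In particular, vector chromatic number $O(\log d)$ forces $\alpha=\Omega(n\log d/d)$, just as triangle-freeness does. For this range, the clique-number bound of [4] gives only $\Omega\big((n/d)\sqrt{\log d/\log\log d}\big)$.

### Method and credit

Our proof shares its resampling step with the local occupancy method of Davies, Kang, Pirot and Sereni [8], as used by Dhawan [9]. The method descends from Shearer [17]. One resamples a random independent set locally, derives an inequality between local statistics, and sums it over the vertices. Dhawan showed that the method survives when "no cliques in a neighbourhood" is relaxed to "few cliques".

Our argument differs in two ways. First, the random set itself may contain edges at a price. Second, we replace the Ramsey estimate inside each neighbourhood, which is where the $\log\log d$ factors arise, by a quadratic inequality. We multiply the local occupancy defect of each vertex by its colouring vector, sum, and take the squared norm. The resulting bound lets us remove the edges gradually.

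The expansion of this square is a Bochner-type identity. Such identities are used to prove spectral gaps [6], recently in combination with the least adjacency eigenvalue [18]. The idea of analysing Glauber dynamics through local stationarity, without proving mixing, is due to Liu, Mohanty, Raghavendra, Rajaraman and Wu [16]. We prove below everything we need from these methods.

## 2. Second-order local occupancy

For $S\subseteq V$, let $e(S)$ be the number of edges inside $S$. Fix $\beta>0$ and $0<\lambda\le1$. The *soft-core model* is the distribution
$$\mu(S)=\frac1Z\,\lambda^{|S|}e^{-\beta e(S)}\qquad(S\subseteq V),$$
where $Z$ is the normalizing constant. The hard-core model is its limit as $\beta\to\infty$.

Define the following functions of $S$:
$$s_u=\mathbf 1[u\in S],\qquad r_u=\lambda e^{-\beta|N(u)\cap S|},\qquad T_u=s_u-r_u(1-s_u).$$
Note that $r_u$ does not depend on $s_u$, that $0<r_u\le1$, and that $|T_u|\le1$.

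Let $P_u$ be the Markov kernel that keeps $S\setminus\{u\}$ fixed and includes $u$ with probability $r_u/(1+r_u)$. This resamples $s_u$ from its conditional law under $\mu$. For an arbitrary distribution $\nu$ on subsets of $V$, put
$$\delta_u=\|\nu-\nu P_u\|_1,\qquad \delta=\sum_u\delta_u.$$
Thus $\delta=0$ when $\nu=\mu$.

Under $\nu P_u$, the conditional expectation of $T_u$ given $S\setminus\{u\}$ is zero. Consequently,
$$|\mathbb E_\nu[T_uf]|\le\delta_u\qquad\text{whenever $|f|\le1$ and $f$ does not depend on $s_u$.}\tag{2}$$

**Lemma 3.** *If $G$ is vector $(k+1)$-colourable and has $n$ vertices, then every distribution $\nu$ satisfies*
$$\mathbb E_\nu e(S)\le\frac{k}{e^\beta-1}\,\mathbb E_\nu|S|+\frac{kn\delta}{2(1-e^{-\beta})}.$$

*Proof.* All expectations are under $\nu$. Let $(z_u)$ be a vector colouring. We expand $\mathbb E\|\sum_uT_uz_u\|^2$.

For the diagonal terms,
$$T_u^2=s_u+r_u^2(1-s_u)\le s_u+r_u(1-s_u)=2s_u-T_u.$$
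By (2), it follows that
$$\sum_u\mathbb E T_u^2\le2\,\mathbb E|S|+\delta.\tag{3}$$

For $u\ne v$, define $T_v^u(S)=T_v(S\setminus\{u\})$. If $uv\notin E$, then $T_v=T_v^u$. If $uv\in E$ and $u\in S$, then deleting $u$ multiplies $r_v$ by $e^\beta$. So for $uv\in E$,
$$T_v-T_v^u=(e^\beta-1)\,s_u\,r_v(1-s_v)=(e^\beta-1)\,s_u(s_v-T_v).$$
Since $T_us_u=s_u$, for all $u\ne v$ we obtain
$$T_uT_v=T_uT_v^u+\mathbf 1[uv\in E]\,(e^\beta-1)(s_us_v-s_uT_v).\tag{4}$$

By (2), $|\mathbb E[T_uT_v^u]|\le\delta_u$ and $|\mathbb E[s_uT_v]|\le\delta_v$. Multiply (4) by $\langle z_u,z_v\rangle$, take expectations, and sum over ordered pairs. All the inner products lie in $[-1,1]$, and those on edges are at most $-1/k$. Hence
$$\sum_{u\ne v}\langle z_u,z_v\rangle\,\mathbb E[T_uT_v]\le(n-1)\delta+(e^\beta-1)\Big(-\frac2k\,\mathbb E e(S)+n\delta\Big).$$
Adding (3) gives
$$0\le\mathbb E\Big\|\sum_uT_uz_u\Big\|^2\le2\,\mathbb E|S|-\frac{2(e^\beta-1)}k\,\mathbb E e(S)+e^\beta n\delta.$$
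Rearranging proves the lemma. ∎

## 3. Annealing: proof of Theorem 2

### Free energy

From now on we tie the fugacity to $\beta$ by setting
$$\lambda(\beta)=(1-e^{-\beta})^k.$$
Write $\mu_\beta$, $Z_\beta$ and $\delta_\beta(\nu)$ for the corresponding $\mu$, $Z$ and $\delta$ of Section 2. Let $P^\beta=\frac1n\sum_uP_u$ be one step of Glauber dynamics at these parameters.

With $H$ denoting Shannon entropy, define
$$\Phi_\beta(\nu)=H(\nu)+\log\lambda(\beta)\cdot\mathbb E_\nu|S|-\beta\,\mathbb E_\nu e(S)=\log Z_\beta-\mathrm{KL}(\nu\,\|\,\mu_\beta).$$
For fixed $\nu$, Lemma 3 gives
$$\frac{\partial}{\partial\beta}\Phi_\beta(\nu)=\frac{k\,\mathbb E_\nu|S|}{e^\beta-1}-\mathbb E_\nu e(S)\ \ge\ -\frac{kn\,\delta_\beta(\nu)}{2(1-e^{-\beta})}.\tag{5}$$
The formula for the derivative also shows that $\Phi_\beta(\nu)$ is concave in $\beta$.

*Remark.* At $\nu=\mu_\beta$, the middle expression in (5) equals $\frac{d}{d\beta}\log Z_\beta$, and the right side is zero. So $Z_\beta$ is nondecreasing. Letting $\beta\to\infty$ shows that, for every $\beta>0$, the number of independent sets of $G$ is at least
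$$\sum_{S\subseteq V}(1-e^{-\beta})^{k|S|}e^{-\beta e(S)}.$$
The argument below is an algorithmic form of this comparison.

**Lemma 4.** *For every distribution $\nu$,*
$$\Phi_\beta(\nu P^\beta)-\Phi_\beta(\nu)\ge\frac{\delta_\beta(\nu)^2}{2n^2}.$$

*Proof.* The measures $\nu$ and $\nu P_u$ give the same law to $S\setminus\{u\}$. The measures $\nu P_u$ and $\mu_\beta$ give the same conditional law to $s_u$. By the chain rule,
$$\mathrm{KL}(\nu\|\mu_\beta)=\mathrm{KL}(\nu\|\nu P_u)+\mathrm{KL}(\nu P_u\|\mu_\beta).$$
Pinsker's inequality therefore gives $\Phi_\beta(\nu P_u)-\Phi_\beta(\nu)\ge\delta_u^2/2$. Since $\Phi_\beta$ is concave in $\nu$, the gain under $P^\beta$ is at least $\frac1{2n}\sum_u\delta_u^2$. Now apply Cauchy–Schwarz. ∎

### The algorithm

Set
$$L=\log d,\quad \beta_0=b(k,d),\quad p=\frac{L}{4\beta_0d},\quad m=\lceil k^2n^4d\rceil,\quad h=\frac Lm,\quad \beta_j=\beta_0+jh.$$
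Using $k\ge1$ and $1\le L\le(4/e)d^{1/4}$, we have
$$\lambda(\beta_0)=d^{-1/4},\qquad \beta_0\ge1-e^{-\beta_0}\ge d^{-1/4},\qquad p\le d^{-1/2}.\tag{6}$$

1. Form $S_0$ by including each vertex independently with probability $p$.
2. For $j=1,\dots,m$, obtain $S_j$ from $S_{j-1}$ by one step of $P^{\beta_j}$.
3. Delete one endpoint of each edge inside $S_m$, obtaining an independent set $I_1$.
4. Find an independent set $I_2$ of size at least $n/(d+1)$ by the minimum-degree greedy algorithm, which attains Turán's bound (see [13]).
5. Output the larger of $I_1$ and $I_2$, and call it $I$.

The algorithm does not need the vector colouring. Let $\nu_j$ be the law of $S_j$.

### Analysis

**The initial free energy is large.** We have $H(\nu_0)\ge np\log(1/p)$ and $\mathbb E e(S_0)\le p^2nd/2$. By (6),
$$\Phi_{\beta_0}(\nu_0)\ge np\Big(\frac L2-\frac L4-\frac{\beta_0pd}2\Big)=\frac{npL}8=\frac{nL^2}{32\beta_0d}.\tag{7}$$

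**Annealing loses at most 1.** Put $M=knd^{1/4}/2$. Fix $j\ge1$ and write $\delta=\delta_{\beta_j}(\nu_{j-1})$. Concavity in $\beta$, together with (5) and (6), gives
$$\Phi_{\beta_j}(\nu_{j-1})-\Phi_{\beta_{j-1}}(\nu_{j-1})\ \ge\ h\,\frac{\partial}{\partial\beta}\Phi_\beta(\nu_{j-1})\Big|_{\beta=\beta_j}\ \ge\ -hM\delta.$$
Adding the gain from Lemma 4 and minimizing over $\delta$,
$$\Phi_{\beta_j}(\nu_j)-\Phi_{\beta_{j-1}}(\nu_{j-1})\ge\frac{\delta^2}{2n^2}-hM\delta\ge-\frac{h^2M^2n^2}2.$$
Summing over $j$ gives
$$\Phi_{\beta_0}(\nu_0)-\Phi_{\beta_m}(\nu_m)\le\frac{L^2k^2n^4\sqrt d}{8m}\le\frac{L^2}{8\sqrt d}\le1.\tag{8}$$

**Large final free energy forces a large output.** The relative entropy of $\nu_m$ with respect to the distribution $S\mapsto d^{-|S|}(1+1/d)^{-n}$ is nonnegative. Therefore
$$H(\nu_m)\le L\,\mathbb E|S_m|+n/d.$$
Since $\lambda(\beta_m)\le1$ and $\beta_m\ge L$, we get
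$$\Phi_{\beta_m}(\nu_m)\le L\,\mathbb E\big[|S_m|-e(S_m)\big]+\frac nd\le L\,\mathbb E|I_1|+2|I_2|.\tag{9}$$

Combining (7), (8) and (9), and using $|I|\ge1$,
$$\frac{nL^2}{32\beta_0d}\le(L+3)\,\mathbb E|I|\le4L\,\mathbb E|I|.$$
This proves Theorem 2. ∎

## 4. Weights

Theorem 2 assumes only a bound on the average degree. This allows us to handle weights by splitting vertices along a binary tree.

**Lemma 5.** *Let $G$ be a vector $(k+1)$-colourable graph on $n$ vertices with maximum degree at most $d$, where $d\ge2$. Put $D=2d$. For any $w\ge0$, one run of the algorithm of Theorem 2, on a graph with at most $2n^2$ vertices, yields an independent set $I$ of $G$ with*
$$\mathbb E\,w(I)\ge\frac{w(V)\log D}{512\,D\,b(k,D)}.$$

*Proof.* We may assume $w\not\equiv0$ and scale so that the largest weight is $2n$. Discard the vertices of weight less than 1. This loses at most $n\le w(V)/2$. Round each remaining weight down to a power of two, $2^{\ell(u)}$ with $\ell(u)\ge0$. Then $n^*=\sum_u2^{\ell(u)}$ satisfies
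$$w(V)/4\le n^*\le2n^2.$$

Define a graph $G^*$ on the $n^*$ pairs $(u,\sigma)$ with $\sigma\in\{0,1\}^{\ell(u)}$. Join $(u,\sigma)$ to $(v,\tau)$ if $uv\in E$ and one of the two strings is a prefix of the other, allowing equality.

An edge $uv$ gives rise to $\max(2^{\ell(u)},2^{\ell(v)})\le2^{\ell(u)}+2^{\ell(v)}$ edges. So $G^*$ has at most $dn^*$ edges, and its average degree is at most $D$. Assigning $z_u$ to $(u,\sigma)$ shows that $G^*$ is vector $(k+1)$-colourable. Theorem 2 therefore produces an independent set $J$ of $G^*$ with
$$\mathbb E|J|\ge \frac{n^*\log D}{128\,D\,b(k,D)}.$$

Choose a uniformly random binary string $\xi$ of length $\max_u\ell(u)$, and let
$$I=\{u:(u,\sigma)\in J\text{ for some prefix $\sigma$ of }\xi\}.$$
Of any two prefixes of $\xi$, one is a prefix of the other. Hence $I$ is independent in $G$. For each $u$ exactly one string of length $\ell(u)$ is a prefix of $\xi$, so
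$$\mathbb E[w(I)\mid J]=\sum_{(u,\sigma)\in J}w_u2^{-\ell(u)}\ge|J|.$$
The lemma follows. ∎

## 5. Proof of Theorem 1

Let $x\in\mathrm{TH}(G)$, with vectors as in (1), and put $D=2d$. For $0<t\le1$ define
$$U_t=\{u:x_u\ge\max(t,1/n)\}.$$
There are at most $n$ distinct nonempty sets of this form.

**Each $G[U_t]$ has a vector colouring.** Suppose $U_t\neq\varnothing$, and let $k_t=1/\min_{u\in U_t}x_u$. Then $1\le k_t\le\min(1/t,n)$. For $u\in U_t$ put $y_u=a_u/x_u-a_0$. By (1),
$$\|y_u\|^2=\frac1{x_u}-1\le k_t,\qquad \langle y_u,y_v\rangle=-1\quad\text{for every edge $uv$ of $G[U_t]$}.$$
Normalizing the $y_u$ gives a vector $(k_t+1)$-colouring of $G[U_t]$. A vertex with $y_u=0$ is isolated in $G[U_t]$ and can be given any unit vector.

**Rounding.** Apply Lemma 5 to each distinct nonempty $G[U_t]$. Add a single vertex of maximum weight $w_{\max}$ as one further candidate, and output the heaviest candidate. Let $A$ be the expected weight of the output.

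Then $A\ge w_{\max}$. Since $b$ increases with its first argument, for every $t\in(0,1]$ we also have
$$w(U_t)\le\frac{512\,AD}{\log D}\,b(1/t,D).$$
Expanding the logarithm as a power series gives
$$\int_0^1b(1/t,D)\,dt\le\int_0^\infty\sum_{j\ge1}\frac{D^{-jt/4}}j\,dt=\frac4{\log D}\sum_{j\ge1}\frac1{j^2}=\frac{2\pi^2}{3\log D}.$$
The vertices with $x_u<1/n$ contribute at most $w_{\max}$ to $\sum_uw_ux_u$. Therefore
$$\sum_uw_ux_u\le w_{\max}+\int_0^1w(U_t)\,dt\le A\Big(1+\frac{1024\pi^2}3\cdot\frac{2d}{\log^2(2d)}\Big)\le7000\,\frac{d}{\log^2d}\,A.\tag{10}$$
The last step uses $d/\log^2d>1$. Since $A\le\alpha(G,w)$, taking $x$ optimal proves the inequality in Theorem 1.

**Implementation.** Weak optimization over $\mathrm{TH}(G)$ takes polynomial time [11, §9.3]. The body is convex and contains the simplex spanned by the origin and the coordinate vectors. Moving an approximate optimizer slightly towards the centre of this simplex therefore makes it exactly feasible. So we can compute a rational $x\in\mathrm{TH}(G)$ with $\sum_uw_ux_u\ge\vartheta(G,w)/2$.

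The rounding uses at most $n$ annealing runs, each on at most $2n^2$ vertices and with $k\le n$. The total number of steps is polynomial in $n$ and $d$.

The output weight has mean $A$ and never exceeds $nw_{\max}\le nA$. Hence it is at least $A/2$ with probability at least $1/(2n)$. Computing all sampling probabilities to a sufficiently small inverse-polynomial error changes this probability by at most $1/(4n)$. The best of $4n^2$ independent repetitions thus has weight at least $A/2$ with probability at least $1-e^{-n}$. By (10), this weight is $\Omega(\vartheta(G,w)\log^2d/d)$. ∎

## 6. Tightness

For completeness we give a short unconditional matching example. It is the conflict graph, in the sense of Feige et al. [10], of a random system of conjunctions.

**Proposition 6.** *Let $q\ge2$ and $s\ge3$ be integers, and put $d=32sq^s$ and $k=2s(q-1)$. There is a vector $(k+1)$-colourable graph $G=(V,E)$ of maximum degree at most $d$ such that*
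$$\alpha(G)\le\frac{2|V|}{q^s}\qquad\text{and}\qquad\vartheta(G)\ge\frac{|V|}{k+1}.$$

*Proof.* Let $N$ be a large multiple of $s$, and put $m=2N/s$ and $n=q^sm$. A *pattern* is a map from a $2s$-element subset of $[N]$ to $[q]$. Choose $n$ patterns independently and uniformly.

A fixed element of $[q]^N$ extends a random pattern with probability $q^{-2s}$. The probability that some element extends at least $m$ of the chosen patterns is therefore at most
$$q^N\binom nm q^{-2sm}\le q^N(eq^{-s})^m=(e^{2/s}/q)^N.$$
This tends to zero as $N\to\infty$, because $e^{2/3}<2$.

Call a chosen pattern *bad* if its domain meets the domains of more than $d$ others, or shares at least two coordinates with another domain. The expected number of other domains that it meets is at most $4s^2n/N=d/4$. The probability that it shares two coordinates with another domain is at most $(2s)^4n/N^2=o(1)$. So each pattern is bad with probability at most $1/4+o(1)$.

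By Markov's inequality, more than half of the patterns are bad with probability at most $1/2+o(1)$. We may therefore fix an outcome in which at least $n/2$ patterns are not bad and no element of $[q]^N$ extends $m$ patterns.

Let $V$ be the set of patterns that are not bad, and join two of them if they disagree on a common coordinate. The maximum degree is at most $d$. The patterns in an independent set have a common extension, so $\alpha(G)<m\le2|V|/q^s$.

For each $i\in[N]$ take unit vectors $y_{i,1},\dots,y_{i,q}$ with pairwise inner products $-1/(q-1)$, using orthogonal subspaces for different $i$. Define the unit vectors
$$z_u=\frac1{\sqrt{2s}}\sum_{i\in\operatorname{dom}u}y_{i,u(i)}.$$
Adjacent patterns share exactly one coordinate, so $\langle z_u,z_v\rangle=-1/k$ on every edge.

Finally, let $a_0$ be a unit vector orthogonal to all the $z_u$, and put $a_u=(a_0+\sqrt k\,z_u)/(k+1)$. These vectors satisfy (1) with $x_u=1/(k+1)$ for all $u$. ∎

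For $q=2$, Proposition 6 gives
$$\frac{\vartheta(G)}{\alpha(G)}\ge\frac{d}{64s(2s+1)}=\Omega\Big(\frac d{\log^2d}\Big).$$
Consecutive values of $32s2^s$ differ by a factor less than 3. Together with Theorem 1, this shows that **the worst-case ratio $\vartheta(G)/\alpha(G)$ over graphs of maximum degree at most $d$ is $\Theta(d/\log^2d)$.**

For general $q$, these graphs have $\log d=\Theta(s\log q)$ and $b(k,d)=O(\log q)$. Theorem 2 gives $\alpha(G)=\Omega(s|V|/d)$, while Proposition 6 gives $\alpha(G)\le64s|V|/d$. So Theorem 2 is tight up to an absolute constant on this entire family.
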